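\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newcounter{foo}
\renewcommand{\thefoo}{\Alph{foo}}
\newtheorem{theo}[foo]{Theorem}
\newtheorem{cor}[foo]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ms}{\mathsf}
\newcommand{\mk}{\mathfrak}
\newcommand{\mc}{\mathcal}
\newcommand{\G}{\ms G}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbf F}
\newcommand{\gp}{\mathbf F_\Theta}
\newcommand{\PV}{\mathbf P(V)}
\newcommand{\grf}{\pi_1(S)}
\newcommand{\bg}{\partial_\infty\Gamma}
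\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Hdim}{\dim_{\mathrm H}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}

\title[Positivity and Bowen rigidity]{Positivity and Bowen rigidity in higher rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Guichard, Labourie and Wienhard introduced $\Theta$-positive representations of surface groups and proved that they are Anosov. We show that these representations are characterized by a numerical condition.

Let $\Gamma$ be a finitely generated, one-ended, Zariski dense subgroup of a semi-simple Lie group. We prove that the critical exponent of $\Gamma$ for any simple root is at least~$1$, and that equality forces $\Gamma$ to be virtually a surface group with a rectifiable limit curve. In the presence of a $\Theta$-positive structure, equality holds for all the roots in $\Theta$ if and only if $\Gamma$ is virtually a $\Theta$-positive surface group. The group $\Gamma$ is not assumed to be hyperbolic or Anosov.

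For Anosov groups we prove the same statement for the Hausdorff dimension of the limit set. This extends Bowen's rigidity theorem to higher rank.
\end{abstract}

\maketitle

\section{Introduction}
Let $S$ be a closed oriented surface of genus at least~$2$. The Fuchsian representations of $\grf$ can be recognized from a single number, in two ways. Among the representations into $\ms{PSL}_2(\R)$, they are those with extremal Euler number~\cite{Goldman}. Among the quasi-Fuchsian representations into $\ms{PSL}_2(\C)$, they are those whose limit set has Hausdorff dimension~$1$, or equivalently whose critical exponent is~$1$. The latter statement is Bowen's rigidity theorem~\cite{Bowen}.

In higher rank, the role of Fuchsian representations is played by the {\em $\Theta$-positive representations} of Guichard, Labourie and Wienhard~\cite{GLW}. They are defined when the target group $\G$ has a positive structure relative to a set $\Theta$ of simple roots, in the sense of Guichard and Wienhard~\cite{GW}. They include Hitchin representations~\cite{Labourie,FG} and maximal representations into groups of tube type~\cite{BIW}. They are Anosov~\cite{GLW} and they fill connected components of the representation variety~\cite{BGLPW}.

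The characterization by the Euler number extends to maximal representations, which are defined by it. In general, positivity is expressed by the existence of a boundary map that respects an algebraically defined order on the flag variety~$\gp$. The purpose of this paper is to show that Bowen's characterization extends to all positive structures. Moreover, it singles out positive surface groups among groups that are not assumed to be surface groups.

Throughout, $\G$ is a connected semi-simple Lie group with trivial center and no compact factor, and $\mu$ is its Cartan projection. The {\em critical exponent} of a countable subgroup $\Gamma$ for a simple root $\alpha$ is
\[
\delta_\alpha(\Gamma)=\inf\Bigl\{s>0 \Bigm| \sum_{\gamma\in\Gamma}e^{-s\,\alpha(\mu(\gamma))}<\infty\Bigr\}\in[0,\infty]\ .
\]
The group $\Gamma$ is {\em $\Theta$-divergent} if $\alpha\circ\mu$ is a proper function on $\Gamma$ for every $\alpha$ in~$\Theta$. This holds when the corresponding exponents are finite. A $\Theta$-divergent group has a {\em limit set} $\Lambda_\Theta$ in~$\gp$. We say that $\Gamma$ is {\em virtually $\Theta$-positive} if a subgroup of finite index is the image of a $\Theta$-positive representation of a closed surface group.

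\begin{theo}\label{thm:main}
Assume that $\G$ has a positive structure relative to~$\Theta$. Let $\Gamma$ be a finitely generated, one-ended, Zariski dense subgroup of~$\G$. Then $\delta_\alpha(\Gamma)\geq 1$ for every simple root~$\alpha$, and the following are equivalent:
\begin{enumerate}
\item $\Gamma$ is virtually $\Theta$-positive;
\item $\delta_\alpha(\Gamma)=1$ for every $\alpha$ in $\Theta$;
\item $\Gamma$ is $\Theta$-divergent and $\Lambda_\Theta$ has finite one-dimensional Hausdorff measure.
\end{enumerate}
\end{theo}

Thus the surface, the boundary map, the Anosov property and positivity all follow from minimal growth. For a representation $\rho$ of $\grf$, define $\delta_\alpha(\rho)$ by summing over $\grf$. We obtain an inequality of Milnor--Wood type whose equality case is positivity.

\begin{cor}\label{cor:rep}
Assume that $\G$ has a positive structure relative to~$\Theta$, and let $\rho\colon\grf\to\G$ have Zariski dense image. Then
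\[
\max_{\alpha\in\Theta}\delta_\alpha(\rho)\geq 1\ ,
\]
with equality if and only if $\rho$ is $\Theta$-positive.
\end{cor}

For Anosov groups, the exponent can be replaced by the Hausdorff dimension with respect to a Riemannian metric on~$\gp$.

\begin{theo}\label{thm:bowen}
Assume that $\G$ has a positive structure relative to~$\Theta$. Let $\Gamma$ be a Zariski dense $\Theta$-Anosov subgroup of $\G$ that is not virtually free. Then $\Hdim\Lambda_\Theta\geq 1$, with equality if and only if $\Gamma$ is virtually $\Theta$-positive.
\end{theo}

Both theorems rest on an alternative that holds for every group $\G$ and every simple root.

\begin{theo}\label{thm:alt}
Let $\alpha$ be a simple root of $\G$, and let $\Gamma$ be a finitely generated, Zariski dense, $\alpha$-divergent subgroup. Assume that $\Gamma$ is one-ended, or that it is $\alpha$-Anosov and not virtually free. Then exactly one of the following holds.
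\begin{enumerate}
\item The exponent $\delta_\alpha(\Gamma)$ equals $1$, the group $\Gamma$ is virtually a closed surface group, $\Lambda_\alpha$ is a rectifiable Jordan curve, and the root space $\mk g_\alpha$ is a line.
\item The exponent $\delta_\alpha(\Gamma)$ is greater than $1$ and $\Lambda_\alpha$ has infinite one-dimensional Hausdorff measure. If $\Gamma$ is $\alpha$-Anosov, then $\Hdim\Lambda_\alpha>1$.
\end{enumerate}
\end{theo}

For the full flag variety, the existence of a positive structure becomes part of the conclusion.

\begin{cor}\label{cor:hitchin}
Let $\G$ be simple and let $\Gamma$ be a finitely generated, one-ended, Zariski dense subgroup. Then $\delta_\alpha(\Gamma)=1$ for all simple roots $\alpha$ if and only if $\G$ is split and $\Gamma$ is virtually the image of a Hitchin representation.

Among Zariski dense Borel Anosov subgroups that are not virtually free, the same groups are characterized by having a limit set of Hausdorff dimension~$1$ in the full flag variety.
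\end{cor}

Theorem~\ref{thm:alt} also has consequences for groups without positive structure.

\begin{cor}\label{cor:other}
\begin{enumerate}[leftmargin=*]
\item A finitely generated, one-ended, non-elementary discrete group of isometries of the real hyperbolic space $\mathbf H^n$ has critical exponent~$1$ if and only if it acts cocompactly on a totally geodesic plane.
\item Let $\Gamma$ be a strongly irreducible projective Anosov subgroup of $\ms{SL}_d(\C)$ that is not virtually free. If its limit set in $\mathbf P(\C^d)$ has Hausdorff dimension~$1$, then $\Gamma$ is virtually a surface group, and its image in $\ms{PGL}_d(\C)$ is conjugate into $\ms{PGL}_d(\R)$.
\end{enumerate}
\end{cor}

It was known that positivity implies minimal growth. Potrie and Sambarino~\cite{PS} proved that the simple root exponents of Hitchin representations into $\ms{PSL}_d(\R)$ equal~$1$. Pozzetti, Sambarino and Wienhard~\cite{PSW1,PSW2} computed critical exponents of Anosov groups with Lipschitz limit set, and applied this to maximal representations and to positive representations into $\ms{SO}(p,q)$. Yao~\cite{Yao} treated all positive structures. Our contribution is the converse. We include a short proof of the known direction for Zariski dense groups.

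In higher rank, the converse was known in special situations. In $\ms{SL}_3(\R)$, Barbot~\cite{Barbot} studied the regularity of the limit curves of non-Hitchin Anosov representations, and Li, Pan and Xu~\cite{LPX} proved that the dimension jumps near the reducible ones. In $\ms{PSL}_d(\C)$, Bridgeman, Pozzetti, Sambarino and Wienhard~\cite{BPSW} obtained a local rigidity result near the Hitchin component. The closest earlier result is due to Farre, Pozzetti and Viaggi~\cite{FPV}. They proved that a {\em hyperconvex} surface group in $\ms{PSL}_d(\C)$ whose limit set in the full flag variety has dimension~$1$ is conjugate into $\ms{PSL}_d(\R)$.

In rank one, Bowen's theorem was extended to finitely generated subgroups of $\ms{PSL}_2(\C)$ by Canary and Taylor~\cite{CT} and Bishop and Jones~\cite{BJ}, and to convex cocompact actions on negatively curved spaces by Bonk and Kleiner~\cite{BK}. Kapovich~\cite{Kapovich} proved a rigidity theorem for geometrically finite groups of isometries of $\mathbf H^n$ and conjectured a version for all finitely generated groups. The first part of Corollary~\ref{cor:other} is the case of one-ended groups of exponent~$1$.

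The usual proofs of Bowen's theorem rely on conformality, which fails in higher rank. We study instead the intersections of the limit set with the hyperplanes of a {\em pencil} in a projective embedding of the flag variety. The family of pencils is compact and invariant under the group. A pencil has a {\em fold} if two disjoint pieces of the limit set cross a common interval of its hyperplanes. If every pencil has a fold, then almost every crossing splits into two at a smaller scale. The average number of crossings then grows exponentially, and both the exponent and, in the Anosov case, the dimension exceed~$1$. If some pencil has no fold, the limit set is a rectifiable circle. A blow-up argument then shows that its tangent vectors lie in the cones that define positivity.

The principle that oscillation at all scales creates dimension is that of the wiggly sets of Bishop and Jones~\cite{BJw}. The special directions and the monotone functions that appear in the blow-up are the photons and photon projections of~\cite{BGLPW}. The use of Zariski density to pass from non-negativity to positivity is inspired by~\cite[Section~6]{GLW}.

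\vskip 0.2 truecm
\noindent{\bf Outline of the paper:} Section~\ref{sec:def} fixes the notation and states the results we use on Anosov groups and positivity. Section~\ref{sec:strands} introduces strands, pencils and folds, and treats the case where some pencil has no fold. Section~\ref{sec:growth} treats the opposite case. Section~\ref{sec:rect} describes rectifiable limit curves and completes the proof of Theorem~\ref{thm:alt}. Theorems~\ref{thm:main} and~\ref{thm:bowen} and Corollary~\ref{cor:rep} are proved in Section~\ref{sec:pos}, and the last two corollaries in Section~\ref{sec:cons}.

\tableofcontents

\section{Definitions}\label{sec:def}

\subsection{Lie algebra notations}
Fix a maximal compact subgroup $\ms K$ of~$\G$, a Cartan subspace $\mk a$ and a set $\Delta$ of simple restricted roots. The root spaces are denoted by $\mk g_\beta$, and $\ms M$ is the centralizer of $\mk a$ in~$\ms K$, with Lie algebra~$\mk m$.

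Let $\Theta$ be a nonempty subset of~$\Delta$. Let $\mk u^\pm_\Theta$ be the sum of the spaces $\mk g_{\pm\beta}$, where $\beta$ runs over the positive roots outside the span of $\Delta\smallsetminus\Theta$, and let $\ms U^\pm_\Theta=\exp\mk u^\pm_\Theta$. The normalizer of $\mk u^+_\Theta$ is the parabolic subgroup $\ms P_\Theta=\ms L_\Theta\ms U^+_\Theta$, where $\ms L_\Theta=\ms L_\Theta^\circ\ms M$ is the standard Levi factor. The flag variety is $\gp=\G/\ms P_\Theta$, with base point~$x_\Theta$. The map
\[
\varphi\colon \mk u^-_\Theta\longrightarrow\gp\ ,\qquad \varphi(X)=\exp(X)\, x_\Theta\ ,
\]
is an algebraic isomorphism onto a Zariski open set~$\Omega_\Theta$. When $\Theta=\{\alpha\}$ we use $\alpha$ as an index. The natural projections embed $\gp$ as a submanifold of $\prod_{\alpha\in\Theta}\F_\alpha$.

The spaces $\G$ and $\gp$ are irreducible for the Zariski topology: if a finite union of subsets is Zariski dense, so is one of them. We use this freely.

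For every $g$ in $\G$ choose a Cartan decomposition $g=k_g\exp(\mu(g))\,l_g$ and set
\[
p_\Theta(g)=k_g\,x_\Theta\ ,\qquad w_\Theta(g)=\max_{\alpha\in\Theta}e^{-\alpha(\mu(g))}\ .
\]
The number $w_\Theta(g)$ is the largest eigenvalue of $\Ad(\exp\mu(g))$ on $\mk u^-_\Theta$, and
\begin{equation}\label{eq:chart}
g\, l_g^{-1}\varphi(X)=k_g\,\varphi\bigl(\Ad(\exp\mu(g))X\bigr)\ .
\end{equation}
Multiplying $g$ on either side by a fixed element changes $w_\Theta(g)$ by a bounded factor. In particular, critical exponents do not change on passing to a subgroup of finite index.

\subsection{Limit sets}
Let $\Gamma$ be a $\Theta$-divergent subgroup, so that $w_\Theta(\gamma)$ tends to~$0$ as $\gamma$ goes to infinity in~$\Gamma$. Its limit set $\Lambda_\Theta$ is the compact set of limits of sequences $p_\Theta(\gamma_n)$, where $\gamma_n$ goes to infinity. Formula~\eqref{eq:chart} gives the {\em contraction property}: if $\gamma_n$ goes to infinity, $k_{\gamma_n}\to k$ and $l_{\gamma_n}\to l$, then $\gamma_n$ converges to the constant $kx_\Theta$ uniformly on compact subsets of $l^{-1}\Omega_\Theta$.

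\begin{lemma}\label{lem:limit}
Let $\Gamma$ be $\Theta$-divergent and Zariski dense.
\begin{enumerate}
\item\label{it:lim1} For fixed $s$ in $\Gamma$, the distances from $p_\Theta(\gamma s)$ to $p_\Theta(\gamma)$, and from $p_\Theta(s\gamma)$ to $s\,p_\Theta(\gamma)$, tend to $0$ as $\gamma$ goes to infinity.
\item\label{it:lim2} The set $\Lambda_\Theta$ is invariant and is contained in the closure of every orbit. It is also the limit set of every subgroup of finite index.
\item\label{it:lim3} Every nonempty open subset of $\Lambda_\Theta$ is Zariski dense in $\gp$.
\end{enumerate}
\end{lemma}
\begin{proof}
After extraction, the limit of $p_\Theta(\gamma_n)$ is the limit of $\gamma_nz$ for all $z$ in a dense open set. Comparing the sequences $\gamma_n$, $\gamma_ns$ and $s\gamma_n$ gives~\eqref{it:lim1}. Every orbit is Zariski dense and so meets each set $l^{-1}\Omega_\Theta$. With~\eqref{it:lim1} and the contraction property, this gives~\eqref{it:lim2}. By~\eqref{it:lim2}, finitely many translates of a nonempty open subset cover the Zariski dense set $\Lambda_\Theta$, whence~\eqref{it:lim3}.
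\end{proof}

\subsection{Projective embeddings and Anosov groups}\label{sec:anosov}
For every simple root $\alpha$, there is an irreducible representation of $\G$ on a Euclidean space $V=V_\alpha$ with the following properties; see~\cite[Section~3]{GGKW}. The group $\ms K$ acts by isometries and $\mk a$ by symmetric operators. The highest weight space is a line with stabilizer~$\ms P_\alpha$. The two largest singular values of $g$ are $\|g\|$ and $w_\alpha(g)\|g\|$.

We regard $\F_\alpha$ as a submanifold of $\PV$, and we measure distances in $\PV$ by the sine of the angle. The point $p_\alpha(g)$ is a longest axis of the image of the unit ball by~$g$. Hence, for every nonzero vector~$v$,
\begin{equation}\label{eq:attract}
d\bigl(g[v],p_\alpha(g)\bigr)\leq w_\alpha(g)\,\frac{\|g\|\,\|v\|}{\|gv\|}\ .
\end{equation}

We denote the word length in a finitely generated group by $|\gamma|$. We need only the following properties of Anosov groups; see~\cite{KLP} and~\cite[Theorem~3.2 and Lemma~2.5]{BPS}.

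\begin{fact}\label{fact:anosov}
A finitely generated subgroup $\Gamma$ is $\Theta$-Anosov if and only if there are positive constants $a$ and $C$ such that $w_\Theta(\gamma)\leq Ce^{-a|\gamma|}$ for all~$\gamma$. In that case $\Gamma$ is word hyperbolic and, for $\alpha$ in $\Theta$, there is a constant $C'$ such that the operator norm on $V_\alpha$ satisfies
\[
\|\gamma\|\,\|\gamma'\|\leq C'\|\gamma\gamma'\|\quad\text{whenever}\quad|\gamma\gamma'|=|\gamma|+|\gamma'|\ .
\]
\end{fact}

\subsection{Cones, semigroups and positive representations}
Assume in this paragraph that $\G$ has a positive structure relative to~$\Theta$. The opposite parabolic subgroup $\ms L_\Theta\ms U_\Theta^-$ is then the stabilizer of a point $x^-_\Theta$ of $\gp$, and $\Omega_\Theta$ is the set of points transverse to~$x^-_\Theta$.

For $\alpha$ in $\Theta$, let $\mk v_\alpha$ be the sum of the spaces $\mk g_{-\beta}$ for which $\beta-\alpha$ lies in the span of $\Delta\smallsetminus\Theta$. It is an irreducible $\ms L_\Theta$-module. The next statement collects what we use from~\cite{GW}; see also~\cite[Section~2 and Proposition~3.1]{GLW}.

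\begin{fact}\label{fact:pos}
There are nonempty open convex cones $C_\alpha\subset\mk v_\alpha$, invariant under $\ms L^\circ_\Theta$, whose closures contain no line, and a sequence $\alpha_1,\dots,\alpha_N$ in which every element of $\Theta$ occurs, such that the set
\[
\ms N=\exp(C_{\alpha_1})\cdots\exp(C_{\alpha_N})\subset\ms U^-_\Theta
\]
has the following properties.
\begin{enumerate}
\item\label{it:pos1} It is a semigroup, and $\ms Nx_\Theta$ is a connected component of the set of points transverse to both $x_\Theta$ and $x_\Theta^-$.
\item\label{it:pos2} If $n_1,\dots,n_p$ belong to $\ms U^-_\Theta$, with $p\geq3$ and all $n_i^{-1}n_{i+1}$ in $\ms N$, then $(n_1x_\Theta,\dots,n_px_\Theta)$ is a positive configuration.
\item\label{it:pos3} The same holds after replacing some of the cones $C_\alpha$ by $-C_\alpha$. Every positive triple lies in the $\G$-orbit of a triple $(x_\Theta^-,x_\Theta,nx_\Theta)$ with $n$ in $\ms N$, for some choice of these signs.
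\end{enumerate}
\end{fact}

Positivity of configurations is invariant under $\G$ and under dihedral permutations. A map from a subset of the circle to $\gp$ is {\em positive} if it sends cyclically ordered triples and quadruples to positive ones. A representation of $\grf$ is {\em $\Theta$-positive} if it has an equivariant positive map defined on a nonempty invariant subset of $\partial_\infty\grf$.

\begin{fact}[{\cite[Theorem~A and Section~5]{GLW}}]\label{fact:glw}
A $\Theta$-positive representation of $\grf$ is $\Theta$-Anosov, hence faithful, and has a continuous equivariant positive map defined on all of $\partial_\infty\grf$.
\end{fact}

\section{Strands, pencils and folds}\label{sec:strands}
In this section and the next, $\alpha$ and $\Gamma$ satisfy the hypotheses of Theorem~\ref{thm:alt}. We drop the index $\alpha$ from $\F$, $\Lambda$, $\Omega$, $p$ and $w$, and we fix a finite symmetric generating set $\mc S$ of~$\Gamma$.

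We first define the pieces of the limit set that can be seen from the Cayley graph, and the functions with which we test them. We then prove Proposition~\ref{pro:nofold}, which leads to the first case of Theorem~\ref{thm:alt}.

\subsection{Strands}
A {\em path} is a finite sequence $\gamma_0,\dots,\gamma_k$ in $\Gamma$ with every $\gamma_i^{-1}\gamma_{i+1}$ in~$\mc S$.

\begin{definition}[\sc Strand]
A {\em strand} is a compact subset of $\F$, not reduced to a point, which is the Hausdorff limit of the images by $p$ of a sequence of paths that eventually avoid every finite subset of~$\Gamma$.
\end{definition}

\begin{lemma}\label{lem:strands}
\begin{enumerate}[leftmargin=*]
\item\label{it:str1} Strands are connected subsets of $\Lambda$, and $\Gamma$ permutes them.
\item\label{it:str2} If $z$ belongs to a strand $\Sigma$, then every neighborhood of $z$ in $\Sigma$ contains a strand through~$z$.
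\item\label{it:str3} Every open set that meets $\Lambda$ contains a strand.
\end{enumerate}
\end{lemma}
\begin{proof}
Item~\eqref{it:str1} follows from Lemma~\ref{lem:limit}\eqref{it:lim1}.

For~\eqref{it:str2}, let $B$ be a small closed ball centered at $z$ that does not contain~$\Sigma$. On the approximating paths choose vertices whose images tend to~$z$, and keep the maximal subpaths through these vertices whose images stay in~$B$. A Hausdorff limit of these images contains $z$, lies in $\Sigma\cap B$ and meets the boundary of~$B$.

For~\eqref{it:str3}, we first find a finitely generated one-ended subgroup $\Gamma_0$ with two distinct limit points. If $\Gamma$ is one-ended, take $\Gamma_0=\Gamma$. Otherwise $\Gamma$ is Anosov and not virtually free. By the theorems of Selberg, Grushko and Stallings, a torsion-free subgroup of finite index has a finitely generated one-ended free factor~$\Gamma_0$. By Fact~\ref{fact:anosov}, a nontrivial element $\gamma$ of $\Gamma_0$ is proximal in~$V$. The points $p(\gamma^n)$ tend to its attracting line, while the points $p(\gamma^{-n})$ accumulate in the complementary invariant hyperplane. So $\Gamma_0$ has two limit points.

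Two sequences going to infinity in a one-ended group can be joined by paths going to infinity. Hence there is at least one strand.

Now let $z$ be in~$\Lambda$. Some sequence $\gamma_n$ converges to the constant $z$ uniformly on compact subsets of a set $l^{-1}\Omega$. The union of the strands is nonempty and invariant, so it meets $l^{-1}\Omega$. By~\eqref{it:str2} there is a strand in $l^{-1}\Omega$, and its images by $\gamma_n$ converge to~$z$.
\end{proof}

\subsection{Pencils}
\begin{definition}[\sc Pencil]
A {\em pencil} is an orthonormal pair $\Pi=(\ell,\ell')$ of linear forms on~$V$. Its {\em height function} is $h_\Pi=\ell'/\ell$, defined on the subset $\{\ell\neq0\}$ of $\PV$.
\end{definition}

For $z$ in $\PV$, we write $|\ell(z)|$ for the absolute value of $\ell$ on a unit vector of~$z$. Then
\begin{equation}\label{eq:lip}
|h_\Pi(z)|\leq\frac1{|\ell(z)|}\ ,\qquad |h_\Pi(z)-h_\Pi(z')|\leq\frac{d(z,z')}{|\ell(z)|\,|\ell(z')|}\ .
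\end{equation}

For $g$ in $\G$, let $\Pi g=(\ell_g,\ell'_g)$ be the Gram--Schmidt orthonormalization of the pair $(\ell\circ g,\ell'\circ g)$. This defines a continuous right action of $\G$ on the compact space of pencils, and
\begin{equation}\label{eq:affine}
h_\Pi\circ g=c(\Pi,g)+\omega(\Pi,g)\,h_{\Pi g}\ ,
\end{equation}
where
\[
c(\Pi,g)=\frac{\langle\ell\circ g,\ell'\circ g\rangle}{\|\ell\circ g\|^2}\ ,\qquad
\omega(\Pi,g)=\frac{\|(\ell\circ g)\wedge(\ell'\circ g)\|}{\|\ell\circ g\|^2}>0\ .
\]
Applying~\eqref{eq:affine} twice gives the cocycle relations
\begin{equation}\label{eq:cocycle}
\begin{aligned}
c(\Pi,gg')&=c(\Pi,g)+\omega(\Pi,g)\,c(\Pi g,g')\ ,\\
\omega(\Pi,gg')&=\omega(\Pi,g)\,\omega(\Pi g,g')\ .
\end{aligned}
\end{equation}

\begin{lemma}[\sc Contraction]\label{lem:contract}
Assume that $\|\ell\circ g\|\geq\theta\|g\|$ with $\theta>0$. Then
\[
\omega(\Pi,g)\leq\frac{w(g)}{\theta^{2}}\qquad\text{and}\qquad d(gz,p(g))\leq\frac{w(g)}{\theta\,|\ell_g(z)|}\quad\text{for all }z\in\PV\ .
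\]
The assumption holds if $|\ell(p(g))|\geq\theta$.
\end{lemma}
\begin{proof}
The norm of $g$ on $\bigwedge^2V$ is $w(g)\|g\|^2$, which gives the first inequality. For a unit vector $v$ in $z$, we have $\|gv\|\geq|\ell(gv)|\geq\theta\|g\|\,|\ell_g(z)|$, so the second follows from~\eqref{eq:attract}. For the last claim, evaluate $\ell\circ g$ on a unit vector of $g^{-1}p(g)$.
\end{proof}

\begin{lemma}[\sc Heights as coordinates]\label{lem:coord}
Let $\Pi$ be a pencil and $m=\dim\F$. Every point of $\F$ has a neighborhood in $\F$ on which there are $3m$ functions of the form $h_\Pi\circ\gamma$, with $\gamma$ in $\Gamma$, any $m$ of which form a bi-Lipschitz chart.
\end{lemma}
\begin{proof}
For $z$ in $\F$, let $E_z\subset\ms T_z\F$ be the common kernel of the differentials of those functions $h_\Pi\circ g$, with $g$ in $\G$, that are defined at~$z$. The distribution $E$ is $\G$-invariant and involutive. It therefore corresponds to a subalgebra of $\mk g$ containing the Lie algebra of~$\ms P_\alpha$. The latter is a maximal subalgebra, so $E=0$ or $E=\ms T\F$. No open subset of $\F$ lies in a hyperplane, so $h_\Pi$ is not locally constant on~$\F$, and $E=0$.

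Thus, for a nonzero vector $u$ in $\ms T_z\F$, the condition $\mathrm d(h_\Pi\circ g)(u)\neq0$ defines a nonempty Zariski open subset of~$\G$. It follows that the differentials at $z$ of the functions $h_\Pi\circ\gamma$ do not lie in a finite union of hyperplanes. We can then choose $3m$ of them successively so that any $m$ form a basis, and conclude by the inverse function theorem.
\end{proof}

\subsection{Pencils without folds}
\begin{definition}[\sc Fold]
A {\em fold} of a pencil $\Pi$ is a pair of disjoint strands $\Sigma^+$ and $\Sigma^-$, contained in the domain of $h_\Pi$, such that $h_\Pi(\Sigma^+)\cap h_\Pi(\Sigma^-)$ has nonempty interior.
\end{definition}

\begin{proposition}[\sc No fold]\label{pro:nofold}
Assume that some pencil has no fold. Then $\Lambda$ is a rectifiable Jordan curve. Moreover, $\Gamma$ has a subgroup $\Gamma'$ of finite index that is isomorphic to the fundamental group of a closed oriented hyperbolic surface, and there is a $\Gamma'$-equivariant homeomorphism from $\bg'$ to~$\Lambda$.
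\end{proposition}
\begin{proof}
Let $\Pi$ have no fold, and let $\mc F$ be the countable family of functions $h_\Pi\circ\gamma$, with $\gamma$ in~$\Gamma$. Since $\Gamma$ permutes strands, no function in $\mc F$ maps two disjoint strands onto intervals with a common interior point. Let $\Lambda'$ be the union of all strands.

\vskip 0.2 truecm
\noindent{\sc Step 1:} {\em A family of pairwise disjoint strands is countable.}

By Lemmas~\ref{lem:strands}\eqref{it:str2} and~\ref{lem:coord}, each strand contains a smaller one on which some function of $\mc F$ is defined and not constant. The image then contains an open interval with rational endpoints. In an uncountable family, two strands would share the same function and the same interval, which is excluded.

\vskip 0.2 truecm
\noindent{\sc Step 2:} {\em For $f$ in $\mc F$, all but countably many level sets of $f$ contain at most one point of $\Lambda'$.}

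Fix a countable basis of open sets of the domain of~$f$. For $B$ in this basis, consider the intervals $f(\Sigma)$ that are not reduced to a point, where $\Sigma$ is a strand in~$B$. Let $J_B$ be their union and $J'_B$ the union of their interiors. A point of $J_B\smallsetminus J'_B$ is an endpoint of a component of $J_B'$, so this difference is countable. By Step~1, only countably many level sets of $f$ contain a strand.

Let $t$ avoid all these countable sets, and suppose that $f$ takes the value $t$ at two points of~$\Lambda'$. Separate these points by disjoint basic open sets $B$ and~$B'$. Each of the two points lies on a strand contained in its open set, and $f$ is not constant on that strand. Hence $t$ belongs to $J_B\cap J_{B'}$, and thus to $J'_B\cap J'_{B'}$. This is excluded, which proves Step~2.

By the intermediate value theorem, it follows that $f$ is monotone on every arc of $\Lambda'$ contained in its domain.

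\vskip 0.2 truecm
\noindent{\sc Step 3:} {\em The limit set is a rectifiable Jordan curve.}

Let $W$ and $f_1,\dots,f_{3m}$ be an open set and functions given by Lemma~\ref{lem:coord} around a point of~$\Lambda$. At two distinct points of $W$, at most $m-1$ of these functions take the same value. Let $\Sigma$ be a strand in~$W$. By Step~2, any two points of $\Sigma$ are separated in $\Sigma$ by a third point, namely a suitable level set of some~$f_i$. A compact connected metric space with this property is a dendrite~\cite[Theorem~10.2]{Nadler}, and in particular is arcwise connected. So $\Sigma$ contains an arc~$A$. All the functions $f_i$ are monotone on $A$, so $A$ has finite length.

Let $z$ be a point of $A$ other than its endpoints. At least $3m-2(m-1)$ of the functions $f_i$ take at $z$ a value different from their values at both endpoints. We may assume that $f_1,\dots,f_m$ do. Then $z$ has an open neighborhood $W'\subset W$ such that $f_i(W')\subset f_i(A)$ for $i\leq m$.

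If $\Lambda$ met $W'\smallsetminus A$, this open set would contain a strand. One of $f_1,\dots,f_m$ would be non-constant on that strand, and would take an interval of values both on the strand and on~$A$. This contradicts Step~2. Hence $\Lambda$ coincides with $A$ near~$z$.

The action of $\Gamma$ on $\Lambda$ is minimal, so $\Lambda$ is a compact one-dimensional manifold of finite length. The stabilizer of a connected component has finite index and also acts minimally on~$\Lambda$, by Lemma~\ref{lem:limit}\eqref{it:lim2}. Thus $\Lambda$ is connected.

\vskip 0.2 truecm
\noindent{\sc Conclusion:} Identify $\Lambda$ with $\R/\mathbb Z$. Let $\Gamma'$ be a torsion-free subgroup of finite index that preserves the orientation of~$\Lambda$, and let $\gamma_n$ go to infinity in~$\Gamma'$. By the contraction property and Lemma~\ref{lem:limit}\eqref{it:lim3}, a subsequence converges to a constant $b$ on a dense subset of~$\Lambda$.

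After a further extraction, suitable lifts of the $\gamma_n$ converge pointwise to a nondecreasing function $F$ on $\R$ with $F(x+1)=F(x)+1$. On a dense set $F$ takes its values in $b+\mathbb Z$, so it is a step function with one jump in each period. By monotonicity, $\gamma_n$ converges to $b$ uniformly on compact sets that avoid the jump.

Therefore $\Gamma'$ acts faithfully on the circle $\Lambda$ as a discrete convergence group. Such an action is topologically conjugate to that of a Fuchsian group~\cite{Tukia,Gabai,CJ}. This Fuchsian group is finitely generated, torsion-free and not free, so it is cocompact.
\end{proof}

\section{Folds and growth}\label{sec:growth}
In this section we obtain the second case of Theorem~\ref{thm:alt}.

\begin{proposition}[\sc Folds force growth]\label{pro:fold}
Assume that every pencil has a fold. Then $\delta_\alpha(\Gamma)>1$ and $\Lambda$ has infinite one-dimensional Hausdorff measure. If $\Gamma$ is $\alpha$-Anosov, then $\Hdim\Lambda>1$.
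\end{proposition}

We first show that most of the heights crossed by a strand are also crossed by small translates of folds lying near that strand. We then iterate this statement.

\subsection{States and moves}
Since strands are connected, a fold of a pencil is also a fold of all nearby pencils. By compactness, we can cover the space of pencils by finitely many open sets $\mc U_j$, and choose a constant $\kappa$ in $(0,1)$ and, for each $j$,
\begin{itemize}
\item two strands $\Sigma_j^+$ and $\Sigma^-_j$, with disjoint compact neighborhoods $N_j^+$ and $N_j^-$ in $\PV$,
\item a compact interval $T_j$ of length $\kappa$,
\end{itemize}
such that every pencil $\Pi=(\ell,\ell')$ in the closure of $\mc U_j$ satisfies
\begin{equation}\label{eq:uniform}
|\ell|\geq\kappa\ \text{ on }\ N_j=N_j^+\cup N_j^-\ ,\qquad T_j\subset h_\Pi(\Sigma_j^+)\cap h_\Pi(\Sigma_j^-)\ .
\end{equation}
By~\eqref{eq:lip}, the interval $T_j$ is contained in $[-1/\kappa,1/\kappa]$.

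\begin{definition}[\sc States and moves]
A {\em state} is a triple $(\Pi,j,\sigma)$, where $\Pi$ belongs to the closure of $\mc U_j$ and $\sigma$ is a sign. A {\em move} from this state is a pair $(\gamma,j')$, with $\gamma$ in $\Gamma$, such that
\[
\Pi\gamma\in\mc U_{j'}\ ,\qquad\gamma N_{j'}\subset N_j^\sigma\ ,\qquad\omega(\Pi,\gamma)<\tfrac12\ ,
\]
and such that the {\em interval of the move}, $c(\Pi,\gamma)+\omega(\Pi,\gamma)T_{j'}$, lies in the interior of~$T_j$.
\end{definition}

Fix $\eta$ in $(0,\kappa^2/2)$ such that each $N_j^\sigma$ contains the closed $(1+\kappa^{-2})\eta$-neighborhood of $\Sigma_j^\sigma$. An element $\gamma$ is {\em deep} for the state $(\Pi,j,\sigma)$ if $w(\gamma)\leq\eta$ and $d(p(\gamma),\Sigma_j^\sigma)\leq\eta$.

\begin{lemma}\label{lem:deep}
Let $\gamma$ be deep for $(\Pi,j,\sigma)$, and write $c=c(\Pi,\gamma)$ and $\omega=\omega(\Pi,\gamma)$. Then
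\[
\omega\leq\kappa^{-2}w(\gamma)\ ,\qquad|c-h_\Pi(p(\gamma))|\leq\kappa^{-4}w(\gamma)\ .
\]
If $[c-\omega/\kappa,c+\omega/\kappa]$ lies in the interior of $T_j$, then it contains the interval of a move $(\gamma,j')$, whose length is $\kappa\omega$.
\end{lemma}
\begin{proof}
The point $p(\gamma)$ belongs to $N_j^\sigma$, so Lemma~\ref{lem:contract} applies with $\theta=\kappa$. It gives $\omega\leq\kappa^{-2}w(\gamma)<1/2$. It also shows that $\gamma$ maps the set $\{|\ell_\gamma|\geq\kappa\}$ into the ball of radius $\kappa^{-2}w(\gamma)$ around $p(\gamma)$, which lies in~$N_j^\sigma$.

This set contains the line $z_0$ orthogonal to $\ker\ell_\gamma$. Since $h_{\Pi\gamma}(z_0)=0$, we have $c=h_\Pi(\gamma z_0)$, and the second inequality follows from~\eqref{eq:lip}. By~\eqref{eq:uniform}, the same set contains $N_{j'}$ whenever $\Pi\gamma$ belongs to~$\mc U_{j'}$. This gives the last claim.
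\end{proof}

\subsection{Covering by moves}
\begin{lemma}[\sc Covering]\label{lem:cover}
For every $\epsilon$ in $(0,1/2)$ there is an integer $L(\epsilon)\geq1$ with the following property. From every state there is a finite family of moves $(\gamma,j')$, with $|\gamma|\leq L(\epsilon)$, whose intervals are pairwise disjoint and have total length greater than $(1-\epsilon)\kappa$.

If $\Gamma$ is $\alpha$-Anosov, one can take $L(\epsilon)=O(\log(1/\epsilon))$.
\end{lemma}
\begin{proof}
Fix a state $(\Pi,j,\sigma)$, and write $c(\gamma)$ and $\omega(\gamma)$ for $c(\Pi,\gamma)$ and $\omega(\Pi,\gamma)$. By~\eqref{eq:cocycle} and compactness, there is a constant $C_0\geq1$, independent of the state, such that for all $\gamma$ in $\Gamma$ and $s$ in $\mc S$,
\begin{equation}\label{eq:edge}
|c(\gamma s)-c(\gamma)|\leq C_0\,\omega(\gamma)\ ,\qquad\omega(\gamma s)\geq\omega(\gamma)/C_0\ .
\end{equation}

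\vskip 0.2 truecm
\noindent{\sc General case:} Let $t$ be interior to~$T_j$. The function $h_\Pi-t$ takes both signs on $\Sigma^\sigma_j$. Consider paths that approximate this strand. Eventually all their vertices are deep and, by Lemma~\ref{lem:deep}, the function $c-t$ takes both signs along them. By~\eqref{eq:edge}, each of these paths has a vertex $\gamma$ with
\[
|c(\gamma)-t|\leq C_0\,\omega(\gamma)\ ,
\]
and $\omega(\gamma)$ tends to $0$ as the path goes to infinity. Put $C_1=C_0+1/\kappa$. By Lemma~\ref{lem:deep}, there are arbitrarily small numbers $\omega$ for which $[t-C_1\omega,t+C_1\omega]$ contains the interval of a move, of length~$\kappa\omega$.

Let $O$ be an open subset of the interior of $T_j$. By the Vitali covering theorem, $O$ contains finitely many disjoint intervals $[t-C_1\omega,t+C_1\omega]$ of this kind that fill at least half of its measure. Hence $O$ contains finitely many disjoint intervals of moves that fill a proportion at least $\kappa/(4C_1)$ of it. We remove them and repeat the argument on the remaining open set. Starting from the interior of $T_j$, we reach a total length greater than $(1-\epsilon)\kappa$ in finitely many rounds.

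For fixed $j$ and $\sigma$, all the conditions required of this finite family are open in~$\Pi$. The space of states is compact, so finitely many families suffice. This gives~$L(\epsilon)$.

\vskip 0.2 truecm
\noindent{\sc Anosov case:} All constants below are independent of the state. Let $T'\subset T_j$ be an open interval, with length $\tau$ and midpoint~$t$. Choose a unit vector $v$ such that $z=[v]$ belongs to $\Sigma_j^\sigma$ and $h_\Pi(z)=t$.

Write $z=\lim p(\zeta_k)$, where $\zeta_k$ goes to infinity in~$\Gamma$. After extraction, geodesics from the identity to $\zeta_k$ converge to a ray $(\gamma_n)$, and $\zeta_k/\|\zeta_k\|$ converges to an operator of norm one with image~$z$. By Fact~\ref{fact:anosov},
\[
\|\gamma_n^{-1}v\|=\lim_{k\to\infty}\frac{\|\gamma_n^{-1}\zeta_k\|}{\|\zeta_k\|}\leq\frac{C'}{\|\gamma_n\|}\ .
\]
This has two consequences. First, by~\eqref{eq:attract}, $d(z,p(\gamma_n))\leq C'w(\gamma_n)$. So there is a uniform $n_0$ such that $\gamma_n$ is deep for $n\geq n_0$, and $\omega(\gamma_n)$ tends to $0$ at a uniform exponential rate. Second, $|\ell_{\gamma_n}(\gamma_n^{-1}z)|\geq\kappa/C'$. By~\eqref{eq:lip} and~\eqref{eq:affine}, this gives
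\[
|t-c(\gamma_n)|\leq C'\omega(\gamma_n)/\kappa\ .
\]

Take the first $n\geq n_0$ such that $(C'+1)\,\omega(\gamma_n)/\kappa<\tau/6$. Then $n=O(1+\log(1/\tau))$, and $\omega(\gamma_n)/\tau$ is bounded below by~\eqref{eq:edge}. By Lemma~\ref{lem:deep}, the element $\gamma_n$ gives a move whose interval lies in the middle third of $T'$ and has length at least $\lambda\tau$, for a uniform $\lambda>0$.

Start from the interior of $T_j$, remove such an interval, and repeat on each remaining component. After $k$ rounds, the remaining components have length at least $3^{-k}\kappa$, and their total length is at most $(1-\lambda)^k\kappa$. The elements used have word length~$O(k)$, and $k=O(\log(1/\epsilon))$ rounds suffice.
\end{proof}

\subsection{The tree of folds}
Fix $\epsilon$, put $L=L(\epsilon)$, and choose for each state a family of moves as in Lemma~\ref{lem:cover}. Fix also a state $(\Pi_0,j_0,+)$, and write $\Pi_0=(\ell_0,\ell_0')$ and $h=h_{\Pi_0}$.

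We build a rooted tree. Its nodes are labelled by triples $(\gamma,j,\sigma)$ such that $(\Pi_0\gamma,j,\sigma)$ is a state, and its root is $(1,j_0,+)$. For each move $(\gamma',j')$ chosen for this state, the node $(\gamma,j,\sigma)$ has two children $(\gamma\gamma',j',+)$ and $(\gamma\gamma',j',-)$, which we call {\em twins}. The {\em territory} and the {\em interval} of the node $(\gamma,j,\sigma)$ are
\[
\gamma N_j^\sigma\qquad\text{and}\qquad T=c(\Pi_0,\gamma)+\omega(\Pi_0,\gamma)\,T_j\ .
\]

\begin{lemma}\label{lem:tree}
\begin{enumerate}[leftmargin=*]
\item\label{it:tree1} Territories and intervals decrease along each branch. On the part of $\Lambda$ lying in the territory of a node, $h$ takes every value in the interval of that node.
\item\label{it:tree2} Two distinct nodes of the same generation have disjoint intervals or disjoint territories.
\item\label{it:tree3} A node of generation $n$ satisfies $|\gamma|\leq nL$ and $|T|\leq2^{-n}$. The sum of the lengths $|T|$ over this generation is at least $2^n(1-\epsilon)^n\kappa$.
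\item\label{it:tree4} The length of the interval and the diameter of the territory of $(\gamma,j,\sigma)$ are $O(w(\gamma))$.
\end{enumerate}
\end{lemma}
\begin{proof}
By~\eqref{eq:cocycle}, the intervals of the children of a node are the images of the intervals of the moves under the increasing affine map from $T_j$ onto~$T$. With the definition of a move, this gives~\eqref{it:tree3} and the first part of~\eqref{it:tree1}. By~\eqref{eq:affine} and~\eqref{eq:uniform}, $T$ is contained in $h(\gamma\Sigma_j^\sigma)$, which gives the second part. Two distinct children of a node either are twins, and have disjoint territories, or have disjoint intervals. This gives~\eqref{it:tree2}.

For~\eqref{it:tree4}, note that $\gamma N_j^\sigma\subset N_{j_0}^+$. Every unit vector $v$ whose direction is in $N_j^\sigma$ therefore satisfies
\[
\kappa\|\gamma v\|\leq|\ell_0(\gamma v)|\leq\|\ell_0\circ\gamma\|\ .
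\]
Each of the finitely many sets $N_j^\sigma$ contains the directions of a basis of~$V$. Hence $\|\ell_0\circ\gamma\|\geq\theta\|\gamma\|$ for a uniform $\theta>0$, and Lemma~\ref{lem:contract} concludes.
\end{proof}

\subsection{Proof of Proposition~\ref{pro:fold}}

\subsubsection{The critical exponent}
Take $\epsilon=1/4$. By Lemma~\ref{lem:tree}\eqref{it:tree2}, distinct nodes of a generation have distinct labels, so an element $\gamma$ occurs a bounded number of times in each generation. Items~\eqref{it:tree3} and~\eqref{it:tree4} then give a constant $c_1>0$ such that, for all~$n$,
\[
\sum_{|\gamma|\leq nL}w(\gamma)\geq c_1\,(3/2)^n\ .
\]
There is also a constant $C_2\geq1$ such that $w(\gamma)\geq C_2^{-|\gamma|}$. Hence, for $s\geq1$,
\[
\sum_{\gamma\in\Gamma}w(\gamma)^s\geq c_1\,(3/2)^n\,C_2^{-(s-1)nL}\ .
\]
For $s>1$ close to $1$, the right-hand side is unbounded in~$n$. Thus $\delta_\alpha(\Gamma)>1$.

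\subsubsection{The length of the limit set}
Keep $\epsilon=1/4$. By Lemma~\ref{lem:tree}, the number of points of $\Lambda\cap N^+_{j_0}$ at which $h=t$ is at least the number of nodes of generation $n$ whose interval contains~$t$. The integral of the latter number over $t$ is at least $(3/2)^n\kappa$, which is unbounded.

The function $h$ is Lipschitz on~$N_{j_0}^+$. For a Lipschitz function on a set of finite one-dimensional Hausdorff measure, the number of preimages has a finite integral~\cite[Theorem~7.7]{Mattila}. So $\Lambda$ has infinite measure.

\subsubsection{The Hausdorff dimension}
Let now $\epsilon$ be arbitrary. Along an infinite branch, $\omega(\Pi_0,\gamma)$ tends to $0$, so $\gamma$ goes to infinity. By Lemma~\ref{lem:tree}, the territories shrink to a point of~$\Lambda$, the {\em end} of the branch. The value of $h$ at this point belongs to all the intervals of the branch.

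Give mass $1$ to the root, and share the mass of each node among its children in proportion to the lengths of their intervals. A node of generation $n$ with interval $T$ receives a mass at most
\[
\kappa^{-1}\,|T|\,2^{-n}(1-\epsilon)^{-n}\ .
\]
This defines a probability measure on branches. Let $\nu$ be its image in $\Lambda$ under the map that sends a branch to its end.

Choose $b\geq1$ such that every generator acts on $\PV$ with Lipschitz constant at most~$2^b$. Let $d_0$ be the smallest of the distances between $N_j^+$ and $N_j^-$. The territories of twins of generation $i$ are at distance at least $d_0\,2^{-bLi}$.

Let $B$ be a closed subset of $N_{j_0}^+$ of diameter at most $2^{-n}$, with $n$ large, and put
\[
q=\Bigl\lfloor\frac{n+\log_2d_0}{bL}\Bigr\rfloor-1\ ,
\]
so that $0\leq q\leq n$. Up to generation $q$, the set $B$ cannot meet the territories of two twins.

Consider the nodes of generation $n$ that lie on a branch ending in~$B$. Their intervals meet $h(B)$, so they all lie in one interval of length~$O(2^{-n})$. At most $2^{n-q}$ of these intervals contain a given number~$t$. Indeed, among the children of a node, only one pair of twins can have $t$ in its interval, and up to generation $q$ only one of the two twins can lead to~$B$. The sum of the lengths of these intervals is therefore $O(2^{-q})$, and
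\[
\nu(B)=O\bigl(2^{-q}\,2^{-n}(1-\epsilon)^{-n}\bigr)\ .
\]
The mass distribution principle gives
\[
\Hdim\Lambda\geq1+\frac1{b\,L(\epsilon)}+\log_2(1-\epsilon)\ .
\]
If $\Gamma$ is Anosov, then $L(\epsilon)=O(\log(1/\epsilon))$, and the right-hand side is greater than $1$ for small~$\epsilon$. This completes the proof of Proposition~\ref{pro:fold}.\qed

\section{Rectifiable limit curves}\label{sec:rect}
In this section $\Theta$ is any nonempty set of simple roots. We describe the tangent vectors of an equivariant curve of finite length in~$\gp$, and we deduce Theorem~\ref{thm:alt}.

\subsection{Photon directions}
Identify the tangent space to $\gp$ at $x_\Theta$ with $\mk u_\Theta^-$ by means of~$\varphi$. For $\alpha$ in $\Theta$, the subspace $\mk g_{-\alpha}$ of this tangent space is invariant under~$\ms P_\Delta$. Since $\G=\ms K\ms P_\Delta$, the closed cone field
\[
\mc C=\bigcup_{\alpha\in\Theta}\ms K\cdot\mk g_{-\alpha}\ \subset\ \ms T\gp
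\]
is $\G$-invariant. Its fiber at $x_\Theta$ is the union of the sets $\Ad(\ms L_\Theta)\mk g_{-\alpha}$.

Let $\pi_\alpha$ be the projection onto $\mk g_{-\alpha}$ along the other root spaces. Since $\alpha$ is simple, $\pi_\alpha\circ\log$ is a homomorphism on $\ms U^-_\Delta$. It vanishes on the stabilizer of $x_\alpha$ in this group. We define
\[
f_\alpha\colon\Omega_\Theta\longrightarrow\mk g_{-\alpha}\ ,\qquad f_\alpha(ux_\Theta)=\pi_\alpha(\log u)\quad\text{for }u\in\ms U_\Delta^-\ .
\]
This function is the pull-back of the function of the same name on~$\Omega_\alpha$.

\begin{proposition}[\sc Rectifiable curves]\label{pro:rect}
Let $\Gamma$ be a Zariski dense subgroup of $\G$ isomorphic to $\grf$. Let $\xi\colon\bg\to\gp$ be a continuous equivariant map of finite length. Then:
\begin{enumerate}
\item\label{it:rect1} for every $\alpha$ in $\Theta$, $\delta_\alpha(\Gamma)=1$;
\item\label{it:rect2} for every $\alpha$ in $\Theta$, the space $\mk g_{-\alpha}$ is a line, and there are $l$ in $\ms K$ and an open arc on which $f_\alpha\circ l\circ\xi$ is defined and monotone;
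\item\label{it:rect3} when $\xi$ is parametrized by arc length, its derivative belongs to $\mc C$ almost everywhere.
\end{enumerate}
\end{proposition}

The proof occupies the next three paragraphs. Note that the image of every open arc is Zariski dense in $\gp$, because finitely many translates of the arc cover~$\bg$.

\subsection{Dyadic arcs}
Let $\Gamma$ act cocompactly on the hyperbolic plane with base point~$o$, and identify $\bg$ with the visual circle at~$o$. For $n\geq2$, let $\mc I_n$ be its subdivision into $2^n$ dyadic arcs. For $I$ in $\mc I_n$, choose $\gamma_I$ such that $\gamma_Io$ is within a fixed distance of the point at distance $n\log2$ on the ray from $o$ to the midpoint of~$I$. By elementary hyperbolic geometry, there are a finite subset $E$ of $\Gamma$ and a finite set $\mc J$ of open arcs such that:
\begin{itemize}
\item the fibers of $I\mapsto\gamma_I$ have bounded size, and the sets $\gamma_IE$ cover $\Gamma$;
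\item if $I'$ is a half of $I$, or is adjacent to $I$ in $\mc I_n$, then $\gamma_I^{-1}\gamma_{I'}$ belongs to $E$;
\item every arc $\gamma_I^{-1}I$ contains an element of $\mc J$.
\end{itemize}

Write $k_I$, $l_I$ and $w_I$ for $k_{\gamma_I}$, $l_{\gamma_I}$ and $w_\Theta(\gamma_I)$, and let
\[
D_I=w_I^{-1}\Ad(\exp\mu(\gamma_I))\big|_{\mk u^-_\Theta}\ .
\]
Let $\mc D$ be the compact set of endomorphisms of $\mk u_\Theta^-$ that act on each root space by a scalar in $[0,1]$, this scalar being $1$ on $\mk g_{-\alpha}$ for at least one $\alpha$ in~$\Theta$. Every $D_I$ belongs to~$\mc D$.

We embed $\gp$, equivariantly under $\ms K$, in a Euclidean space on which $\ms K$ acts orthogonally, and we measure lengths there. The tangent space $\mk u^-_\Theta$ becomes a subspace of this Euclidean space. By~\eqref{eq:chart},
\begin{equation}\label{eq:zoom}
l_I\,\xi(\gamma_I^{-1}y)=\varphi(X)\quad\Longrightarrow\quad\xi(y)=k_I\,\varphi(w_ID_IX)\ .
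\end{equation}
If $y$ and $y'$ correspond in this way to vectors $X$ and $X'$ in a fixed bounded set, then
\begin{equation}\label{eq:chord}
\xi(y')-\xi(y)=w_I\,k_ID_I(X'-X)+O(w_I^2)\ .
\end{equation}
Moreover, the norm of the left-hand side is comparable to $w_I\|D_I(X'-X)\|$, because $\varphi$ is bi-Lipschitz on bounded sets.

We denote by $I^+$ the arc that follows $I$ in $\mc I_n$.

\begin{lemma}[\sc Inscribed polygons]\label{lem:polygon}
\begin{enumerate}[leftmargin=*]
\item\label{it:poly1} There is $c>0$ such that the length of $\xi|_I$ is at least $c\,w_I$ for every dyadic arc $I$.
\item\label{it:poly2} There are points $y_I$ in $I$ and uniformly bounded vectors $X_I$ in $\mk u_\Theta^-$ such that
\[
\xi(y_I)=k_Ix_\Theta+O(w_I)\ ,\qquad\xi(y_{I^+})-\xi(y_I)=w_I\,k_ID_IX_I+O(w_I^2)\ .
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Let $J$ be in $\mc J$ and $(l,D)$ in $\ms K\times\mc D$. By Zariski density, $l\,\xi(J)$ contains two points $\varphi(X)$ and $\varphi(X')$ with $D(X'-X)\neq0$. The same two points of $J$ work for nearby pairs $(l,D)$. By compactness we can keep $X$ and $X'$ bounded, and $D(X'-X)$ away from zero. Applied to $(l_I,D_I)$ and to an arc $J\subset\gamma_I^{-1}I$, this proves~\eqref{it:poly1}.

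In the same way, there is a compact subset $Q$ of $\Omega_\Theta$ with the following property. For all $J$ in $\mc J$, $e$ in $E$ and $l,l'$ in $\ms K$, there is $x$ in $J$ such that $l\,\xi(x)$ and $l'e\,\xi(x)$ belong to~$Q$. Apply this with $J\subset\gamma_{I^+}^{-1}I^+$, $e=\gamma_I^{-1}\gamma_{I^+}$, $l=l_{I^+}$ and $l'=l_I$, and set $y_{I^+}=\gamma_{I^+}x$. Then, for every $I$, both $l_I\xi(\gamma_I^{-1}y_I)$ and $l_I\xi(\gamma_I^{-1}y_{I^+})$ belong to~$Q$. Item~\eqref{it:poly2} follows from~\eqref{eq:zoom} and~\eqref{eq:chord}.
\end{proof}

By the first item, the maximum of $w_I$ over $\mc I_n$ tends to $0$, and the sums of the $w_I$ over $\mc I_n$ are bounded. The lengths of the polygons with vertices $\xi(y_I)$, for $I$ in $\mc I_n$, converge to the length of $\xi$, which is positive. With the second item, we get
\begin{equation}\label{eq:sums}
0<\liminf_{n\to\infty}\sum_{I\in\mc I_n}w_I\leq\limsup_{n\to\infty}\sum_{I\in\mc I_n}w_I<\infty\ .
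\end{equation}

\subsection{Straight arcs}
The {\em excess} $e_I$ of a dyadic arc is the length of $\xi|_I$ minus the distance between the images of its endpoints. Since $\xi$ has finite length,
\begin{equation}\label{eq:excess}
\lim_{n\to\infty}\sum_{I\in\mc I_n}e_I=0\ .
\end{equation}
For ordered points $y<y'<y''$ in $I$, the triangle inequality gives
\begin{equation}\label{eq:triangle}
0\leq\|\xi(y')-\xi(y)\|+\|\xi(y'')-\xi(y')\|-\|\xi(y'')-\xi(y)\|\leq e_I\ .
\end{equation}

\begin{lemma}[\sc Blow-up]\label{lem:blowup}
Consider a sequence of dyadic arcs $I$ whose generations tend to infinity, along which $e_I/w_I\to0$, $D_I\to D$ and $l_I\to l$. Then there is $\alpha$ in $\Theta$ such that $\mk g_{-\alpha}$ is a line, $D=\pi_\alpha$, and $f_\alpha\circ l\circ\xi$ is defined and monotone on some open arc.
\end{lemma}
\begin{proof}
After extraction, all the arcs $\gamma_I^{-1}I$ contain the same open arc~$J$. Shrink $J$ so that $l\,\xi(J)\subset\Omega_\Theta$, and let $F=D\circ\varphi^{-1}\circ l\circ\xi$ on~$J$. For $x<x'<x''$ in $J$, apply~\eqref{eq:triangle} to the images of these points by $\gamma_I$, divide by $w_I$ and use~\eqref{eq:chord}. In the limit,
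\[
\|F(x')-F(x)\|+\|F(x'')-F(x')\|=\|F(x'')-F(x)\|\ .
\]
The norm is Euclidean, so $F$ moves monotonically along an affine line. The set $\varphi^{-1}(l\,\xi(J))$ is Zariski dense in $\mk u^-_\Theta$, so $D$ has rank at most one. Since $D$ belongs to $\mc D$, it equals $\pi_\alpha$ for some $\alpha$ in $\Theta$ such that $\mk g_{-\alpha}$ is a line. Finally $F=f_\alpha\circ l\circ\xi$.
\end{proof}

\subsection{Proof of Proposition~\ref{pro:rect}}
For the first two items, we may project $\xi$ to $\F_\alpha$ and assume that $\Theta=\{\alpha\}$. In the second item, the arc is then shrunk so that its image by $l\circ\xi$ lies in the original set~$\Omega_\Theta$.

\begin{proof}[Proof of item~\eqref{it:rect1}]
The series $\sum_\gamma w_\alpha(\gamma)^s$ and $\sum_Iw_I^s$ converge simultaneously. By~\eqref{eq:sums} they diverge for $s=1$.

Let $r>0$, and let $\mc A$ be the finite set of dyadic arcs $I$ with $w_I\geq r$. Call a half of an element of $\mc A$ {\em free} if it contains no element of~$\mc A$. Distinct free halves have disjoint interiors. Order $\mc A$ by inclusion, so that it becomes a forest. An element without a free half has at least two children, so there are no more such elements than leaves. A leaf has two free halves. Hence the number of free halves is at least~$\sharp\mc A$.

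By Lemma~\ref{lem:polygon}\eqref{it:poly1}, the length of $\xi$ on each free half is at least a constant times~$r$. So $\sharp\mc A=O(1/r)$, and the series converge for every $s>1$.
\end{proof}

\begin{proof}[Proof of item~\eqref{it:rect2}]
By~\eqref{eq:sums} and~\eqref{eq:excess}, the minimum of $e_I/w_I$ over $\mc I_n$ tends to~$0$. We apply Lemma~\ref{lem:blowup} to a subsequence of minimizing arcs.
\end{proof}

\begin{proof}[Proof of item~\eqref{it:rect3}]
Let $\eta_I$ be the distance from $D_I$ to the finite set $\{\pi_\alpha\}_{\alpha\in\Theta}$. These numbers are bounded. By Lemma~\ref{lem:blowup}, for every $\epsilon>0$ there is $\theta>0$ such that, in all large generations, $\eta_I\geq\epsilon$ implies $e_I\geq\theta w_I$. With~\eqref{eq:sums} and~\eqref{eq:excess}, this gives
\begin{equation}\label{eq:small}
\lim_{n\to\infty}\sum_{I\in\mc I_n}w_I(w_I+\eta_I)=0\ .
\end{equation}

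For $z$ in $\gp$ and a vector $u$ of the ambient Euclidean space, let
\[
\Psi(z,u)=\inf\bigl\{\|u\|\,\|z-z'\|+\|u-u'\|\bigm|(z',u')\in\mc C\bigr\}\ .
\]
This function is continuous and positively homogeneous in~$u$. For $u\neq0$ it vanishes only on~$\mc C$. By Lemma~\ref{lem:polygon}\eqref{it:poly2},
\[
\Psi\bigl(\xi(y_I),\,\xi(y_{I^+})-\xi(y_I)\bigr)=O\bigl(w_I(w_I+\eta_I)\bigr)\ .
\]
Parametrize $\xi$ by arc length. Its difference quotients on the subdivisions by the points $y_I$ converge almost everywhere to its derivative~$\dot\xi$. By dominated convergence, the sum over $\mc I_n$ of the left-hand sides tends to $\int\Psi(\xi,\dot\xi)$. This integral vanishes by~\eqref{eq:small}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:alt}}
If every pencil has a fold, the second case holds by Proposition~\ref{pro:fold}. Otherwise Proposition~\ref{pro:nofold} gives a surface subgroup $\Gamma'$ of finite index and an equivariant parametrization of the rectifiable Jordan curve~$\Lambda_\alpha$. The group $\Gamma'$ is Zariski dense, so Proposition~\ref{pro:rect} shows that $\delta_\alpha(\Gamma)=1$ and that $\mk g_\alpha$ is a line. The two cases exclude each other.\qed

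\section{Rectifiable curves are positive}\label{sec:pos}
In this section $\G$ has a positive structure relative to~$\Theta$. The main theorems follow from Theorem~\ref{thm:alt} and the next statement.

\begin{proposition}[\sc Positivity and length]\label{pro:positive}
Let $\Gamma$ be a Zariski dense subgroup of $\G$ isomorphic to $\grf$. A continuous equivariant map $\xi\colon\bg\to\gp$ is positive if and only if it has finite length.
\end{proposition}

\subsection{Choosing the cones}
Assume that $\xi$ has finite length. It is nowhere locally constant, so we may parametrize it by arc length. Fix a point $y_0$ of $\bg$. After conjugating $\Gamma$ we have $\xi(y_0)=x_\Theta$, and near $y_0$ we write
\[
\xi(y)=n(y)\,x_\Theta\ ,\qquad X(y)=n(y)^{-1}\dot n(y)\ ,
\]
where $n$ is a Lipschitz curve in $\ms U^-_\Theta$.

\begin{lemma}[\sc Constant signs]\label{lem:signs}
After replacing some of the cones $C_\alpha$ by their opposites, there is an open arc around $y_0$ on which $X(y)$ belongs almost everywhere to $\bigcup_{\alpha\in\Theta}\overline C_\alpha$.
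\end{lemma}
\begin{proof}
By Proposition~\ref{pro:rect}\eqref{it:rect3} and the invariance of $\mc C$, for almost every $y$ the vector $X(y)$ belongs to one of the sets $\Ad(\ms L_\Theta)\mk g_{-\alpha}\subset\mk v_\alpha$. We treat each root $\alpha$ in $\Theta$ separately. Identify the line $\mk g_{-\alpha}$ with $\R$, so that $\pi_\alpha$ is a linear form on~$\mk v_\alpha$. Let $C^*_\alpha$ be the closed cone of linear forms that are non-negative on~$C_\alpha$. It contains no line.

On $\mk v_\alpha$, the projection $\pi_\alpha$ is a limit of positive multiples of elements of $\Ad(\exp\mk a)$. It therefore maps $\overline C_\alpha$ into itself, and the image is a half-line. So $\mk g_{-\alpha}$ lies in $\overline C_\alpha\cup-\overline C_\alpha$, and the form $\pi_\alpha$ has constant sign on~$C_\alpha$. The group $\ms M$ preserves $\mk g_{-\alpha}$, and preserves $\pi_\alpha$ up to sign. As $\ms L_\Theta=\ms L_\Theta^\circ\ms M=\ms M\ms L_\Theta^\circ$, we obtain
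\begin{equation}\label{eq:cones}
\Ad(\ms L_\Theta)\mk g_{-\alpha}\subset\overline C_\alpha\cup-\overline C_\alpha\ ,\qquad\pi_\alpha\circ\Ad(\ms L_\Theta)\subset C_\alpha^*\cup-C_\alpha^*\ .
\end{equation}

An element $g$ with $gx_\Theta$ in $\Omega_\Theta$ has a unique decomposition $g=u^-m(g)\,u^+$ in $\ms U^-_\Theta\ms L_\Theta\ms U^+_\Theta$, and $m(g)$ is a rational function of~$g$. The group $\ms U_\Theta^+$ acts trivially on the subspace $\mk v_\alpha$ of the tangent space at~$x_\Theta$. Hence
\begin{equation}\label{eq:diff}
\mathrm d_{x_\Theta}(f_\alpha\circ g)=\pi_\alpha\circ\Ad(m(g))\qquad\text{on }\mk v_\alpha\ .
\end{equation}

By Proposition~\ref{pro:rect}\eqref{it:rect2}, some function $f_\alpha\circ l\circ\xi$ is monotone on an open arc~$J$. Finitely many left translates of the set $\{\gamma\mid\gamma y_0\in J\}$ cover $\Gamma$, so this set is Zariski dense. The same is then true of
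\[
\mc G=\{l\gamma\mid\gamma\in\Gamma,\ \gamma y_0\in J\}\ .
\]
For $g$ in $\mc G$, the function $f_\alpha\circ g\circ\xi$ is defined and monotone near~$y_0$. Choose a sign $\sigma_g$ that makes it nondecreasing, and consider the nonzero forms on $\mk v_\alpha$
\[
\lambda_{g,y}=\sigma_g\,\pi_\alpha\circ\Ad\bigl(m(g\,n(y))\bigr)\ .
\]
By~\eqref{eq:diff}, we have $\lambda_{g,y}(X(y))\geq0$ for almost every $y$ near $y_0$ such that $X(y)$ is in~$\mk v_\alpha$. By~\eqref{eq:cones} and continuity, $\lambda_{g,y}$ stays in $C_\alpha^*$ or stays in $-C^*_\alpha$ for $y$ near~$y_0$.

This divides $\mc G$ into two subsets, one of which is Zariski dense. Replacing $C_\alpha$ by $-C_\alpha$ if necessary, we may assume that it is the subset $\mc G^+$ corresponding to~$C^*_\alpha$.

The forms $\lambda_{g,y_0}$, for $g$ in $\mc G^+$, span the dual of~$\mk v_\alpha$. Indeed, by Zariski density, a vector killed by all of them has its whole $\ms L_\Theta$-orbit in the kernel of $\pi_\alpha$, and so vanishes by irreducibility. Choose finitely many elements $g$ of $\mc G^+$ that give a basis. For $y$ near $y_0$, the corresponding forms $\lambda_{g,y}$ are still a basis, and they belong to~$C_\alpha^*$. A vector of $-\overline C_\alpha$ on which they are all non-negative is zero. With the first inclusion in~\eqref{eq:cones}, this proves the lemma.
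\end{proof}

\subsection{Proof of Proposition~\ref{pro:positive}}
Assume first that $\xi$ has finite length. Take the cones and the arc $I$ given by Lemma~\ref{lem:signs}, and let $\ms N$ be the corresponding semigroup. Its closure $\overline{\ms N}$ is a semigroup containing every $\exp(\overline C_\alpha)$.

Let $y<y'$ be in $I$, and divide $[y,y']$ into $k$ arcs of equal length. On each of them, the integral of $X$ is a sum of vectors $Y_\alpha$ in $\overline C_\alpha$, and the increment of $n$ differs from $\prod_\alpha\exp(Y_\alpha)$ by $O(k^{-2})$. Multiplying these increments and letting $k$ tend to infinity, we get
\[
n(y)^{-1}n(y')\in\overline{\ms N}\ .
\]
By Zariski density, there is $y''$ between $y$ and $y'$ such that $\xi(y'')$ is transverse to both $\xi(y)$ and~$\xi(y')$. By Fact~\ref{fact:pos}\eqref{it:pos1}, the elements $n(y)^{-1}n(y'')$ and $n(y'')^{-1}n(y')$ of $\overline{\ms N}$ then belong to~$\ms N$. So does their product $n(y)^{-1}n(y')$.

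By Fact~\ref{fact:pos}\eqref{it:pos2}, the restriction of $\xi$ to $I$ is positive. Every finite subset of $\bg$ can be moved into $I$ by an element of $\Gamma$, so $\xi$ is positive.

\vskip 0.2 truecm
Conversely, assume that $\xi$ is positive, and fix a point $y_\infty$ of~$\bg$. After conjugation, we may assume that $\xi(y_\infty)=x^-_\Theta$ and write $\xi(y)=n(y)x_\Theta$ for $y\neq y_\infty$. By Fact~\ref{fact:pos}\eqref{it:pos3}, we may also assume that $n(y)^{-1}n(y')$ belongs to $\ms N$ for one pair $y<y'$. The set of such pairs is connected and $\xi$ sends distinct points to transverse points. By Fact~\ref{fact:pos}\eqref{it:pos1}, the same then holds for all pairs.

Choose a linear form on $\mk u^-_\Theta$ that vanishes on $[\mk u^-_\Theta,\mk u^-_\Theta]$ and dominates the norm on each cone~$\overline C_\alpha$. It integrates to a homomorphism $\chi\colon\ms U^-_\Theta\to\R$. An element $u$ of $\ms N$ is a product of exponentials of vectors in the cones, so its left-invariant distance to the identity is at most~$\chi(u)$. The length of $n$ on $[y,y']$ is therefore at most $\chi(n(y'))-\chi(n(y))$. As $y_\infty$ is arbitrary, $\xi$ has finite length.\qed

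\subsection{Proofs of Theorems~\ref{thm:main} and~\ref{thm:bowen} and of Corollary~\ref{cor:rep}}
We first assemble the curves obtained for the different roots.

\begin{lemma}\label{lem:assemble}
Assume that, for every $\alpha$ in $\Theta$, the group $\Gamma$ satisfies the hypotheses of Theorem~\ref{thm:alt} and falls in its first case. Then there is a $\Gamma$-equivariant positive map from $\bg$ to $\gp$. In particular $\Gamma$ is virtually $\Theta$-positive.
\end{lemma}
\begin{proof}
By Propositions~\ref{pro:fold} and~\ref{pro:nofold}, there are a surface subgroup $\Gamma'$ of finite index and $\Gamma'$-equivariant homeomorphisms $\xi_\alpha\colon\bg\to\Lambda_\alpha$ of finite length, for $\alpha$ in~$\Theta$.

Let $\gamma_n$ be a sequence in $\Gamma'$ converging to a point $y$ of~$\bg$. After extraction, $k_{\gamma_n}\to k$, $l_{\gamma_n}\to l$, and $\gamma_nx\to y$ for all $x$ in $\bg$ with at most one exception. For each $\alpha$, choose a non-exceptional $x$ such that $\xi_\alpha(x)$ belongs to $l^{-1}\Omega_\alpha$. The contraction property gives $\xi_\alpha(y)=kx_\alpha$.

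Hence the maps $\xi_\alpha$ are the components of a continuous map $\xi$ with values in $\gp$, of finite length, and $\xi(y)=\lim p_\Theta(\gamma_n)$. By Lemma~\ref{lem:limit}\eqref{it:lim1}, this formula holds also for sequences in $\Gamma$, and $\xi$ is $\Gamma$-equivariant. It is positive by Proposition~\ref{pro:positive} applied to~$\Gamma'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $\delta_\alpha(\Gamma)$ is finite, then $\Gamma$ is $\alpha$-divergent and $\delta_\alpha(\Gamma)\geq1$ by Theorem~\ref{thm:alt}.

Assume that $\Gamma$ is virtually $\Theta$-positive. By Fact~\ref{fact:glw} and Proposition~\ref{pro:positive}, a surface subgroup of finite index has a continuous equivariant curve of finite length. Proposition~\ref{pro:rect} gives~(2). This curve contains $\Lambda_\Theta$ by Lemma~\ref{lem:limit}\eqref{it:lim2}, which gives~(3).

Conversely, assume~(2) or~(3). Then $\Gamma$ is $\Theta$-divergent, and the Lipschitz projection from $\gp$ to $\F_\alpha$ maps $\Lambda_\Theta$ onto~$\Lambda_\alpha$. So the second case of Theorem~\ref{thm:alt} is excluded for every $\alpha$ in $\Theta$, and Lemma~\ref{lem:assemble} gives~(1).
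\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bowen}]
For $\alpha$ in $\Theta$, Theorem~\ref{thm:alt} gives $\Hdim\Lambda_\Theta\geq\Hdim\Lambda_\alpha\geq1$. If $\Hdim\Lambda_\Theta=1$, then the first case of that theorem holds for every $\alpha$ in $\Theta$, and Lemma~\ref{lem:assemble} applies. The converse follows from Theorem~\ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:rep}]
If some $\delta_\alpha(\rho)$ is finite, then $\rho$ has finite kernel and is therefore faithful. A positive representation is also faithful. In both cases Theorem~\ref{thm:main} applies to the image of~$\rho$. It gives the inequality, and the equality for positive representations. If equality holds, Lemma~\ref{lem:assemble} provides a positive map that is equivariant under the whole group~$\grf$.
\end{proof}

\section{Hitchin groups, Kleinian groups and complex groups}\label{sec:cons}
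We finally use the last conclusion in the first case of Theorem~\ref{thm:alt}: a root with minimal exponent has multiplicity one.

\begin{proof}[Proof of Corollary~\ref{cor:hitchin}]
If all the exponents equal $1$, or if $\Gamma$ is Borel Anosov with a limit set of dimension~$1$, then the first case of Theorem~\ref{thm:alt} holds for every simple root. The spaces $\mk g_{\pm\alpha}$, for $\alpha$ in $\Delta$, are then lines. The compact algebra $\mk m$ acts trivially on them, and they generate~$\mk g$. So $\mk m=0$ and $\G$ is split.

A split group has a positive structure relative to $\Delta$, and the $\Delta$-positive representations are exactly the Hitchin representations~\cite{FG}. Both statements now follow from Theorems~\ref{thm:main} and~\ref{thm:bowen}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:other}]
(1) Let $\mathbf H^k$ be the smallest invariant totally geodesic subspace. Then $k\geq2$, and the action on $\mathbf H^k$ has finite kernel. Up to finite index, its image is a Zariski dense discrete subgroup of $\ms{SO}_0(k,1)$. The unique simple root $\alpha$ has multiplicity $k-1$, and $\delta_\alpha$ is the usual critical exponent. If this exponent equals $1$, Theorem~\ref{thm:alt} gives $k=2$, and a one-ended finitely generated Fuchsian group is cocompact. The converse is classical.

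(2) Let $\ms H$ be the identity component of the real Zariski closure of $\Gamma$, with Lie algebra~$\mk h$. It acts irreducibly on $\C^d$ with determinant one, so it is semi-simple with finite center. Because $\Gamma$ is projective Anosov, the highest restricted weight space is a complex line $\C v$. A compact factor of $\ms H$ would fix $v$, hence act trivially, so there is none.

The stabilizer of $\C v$ is a parabolic subgroup $\ms P_\Theta$, and the orbit of $\C v$ is a copy of $\gp$ in $\mathbf P(\C^d)$. For an adapted Hermitian norm, the ratio of the second singular value to the first is~$w_\Theta$. Thus the image of $\Gamma\cap\ms H$ in the adjoint group is $\Theta$-Anosov, and its limit set is the given one. By Theorem~\ref{thm:alt}, $\Gamma$ is virtually a surface group and the root spaces $\mk h_{\pm\alpha}$ are lines for all $\alpha$ in~$\Theta$.

Let $\mk l$ be the Lie algebra of $\ms L_\Theta$. Its center is the sum of its intersections with $\mk a$ and with~$\mk m$. An element of the second intersection commutes with $\mk l$ and with the lines $\mk h_{\pm\alpha}$, which together generate~$\mk h$. It is therefore zero, and the center of $\mk l$ lies in~$\mk a$. It follows that the Lie algebra of $\ms P_\Theta$ acts on $\C v$ by a real character.

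The real $\mk h$-module $W$ generated by $v$ then meets $\C v$ in~$\R v$. By irreducibility, $W$ is a real form of~$\C^d$. By Schur's lemma, it is the only $\ms H$-invariant real form up to a scalar. Since $\Gamma$ normalizes $\ms H$, it preserves $\mathbf P(W)$.
\end{proof}

\begin{remark}
Some hypothesis on $\Gamma$ beyond Zariski density is needed, since Schottky groups can have arbitrarily small exponents. Zariski density cannot simply be dropped either. The direct sum of a Fuchsian representation into $\ms{SL}_2(\R)$ and of its conjugate by a reflection has exponent $1$ for the long root of $\ms{Sp}_4(\R)$, but its Toledo invariant is zero. Finally, the first case of Theorem~\ref{thm:alt} for a single root does not make $\Gamma$ positive in general, as the hyperconvex representations of~\cite{PSW1} show. We do not know whether $\Hdim\Lambda_\alpha>1$ holds in the second case of Theorem~\ref{thm:alt} for groups that are not Anosov.
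\end{remark}

\end{document}
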